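\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cE}{\mathcal{E}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\title{A J\"orgens--Calabi--Pogorelov theorem\\ for the Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every entire solution of the Schr\"odinger system with Lebesgue marginals is quadratic, in all dimensions and with no growth assumption. More generally, we classify the solutions when one marginal is any measure at bounded transport distance from Lebesgue measure. In particular, translation invariant balanced weights on $\C^n$ are Gaussian.
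\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{Schr\"odinger potential} for a Borel measure $\mu$ on $\R^n$ is a Borel function $\vp:\R^n\to\R$ such that, for $\mu$-almost every $x$,
\begin{align}\label{eq:S}
\vp(x)=\log\int_{\R^n}e^{\la x,y\ra-\psi(y)}\,dy,\qquad\text{where}\quad
\psi(y):=\log\int_{\R^n}e^{\la x,y\ra-\vp(x)}\,d\mu(x).
\end{align}
We allow $\psi$ to take the value $+\infty$. When $\psi$ is finite, \eqref{eq:S} says that the measure $e^{\la x,y\ra-\vp(x)-\psi(y)}\,d\mu(x)\,dy$ has marginals $\mu$ and $dy$.

This system occurs in two subjects. In probability it is the optimality condition for entropic optimal transport with quadratic cost \cite{Le14}, and it regularizes the Monge--Amp\`ere equation $\det\na^2\vp=\mu$. The case $\mu=dx$ is the model obtained by formally magnifying an entropic plan at the length scale of the noise. In K\"ahler geometry it is the condition for a metric with a torus or translation symmetry to be balanced with respect to a fixed volume form \cite{Do09,Be20}. For instance, when $\mu=dx$ it says that the weight $e^{-\vp(\mathrm{Re}\,z)}$ on $\C^n$ has constant Bergman density.

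Entire solutions of the Monge--Amp\`ere equation are well understood. By the theorem of J\"orgens \cite{Jo54}, Calabi \cite{Ca58} and Pogorelov \cite{Po72}, a convex solution of $\det\na^2u=1$ on $\R^n$ is a quadratic polynomial. Caffarelli and Li extended this classification to right-hand sides that are constant outside a compact set \cite{CL03} or periodic \cite{CL04}. Rougher periodic data are treated in \cite{LL22,JLTT25}.

For the Schr\"odinger system with marginals of finite mass, existence and uniqueness go back to Fortet \cite{Fo40} and Beurling \cite{Be60}, and uniqueness can be read off from the convexity of the dual functional. For marginals of infinite mass that functional is undefined, and there are whole families of solutions. Existence and uniqueness questions for balanced weights on noncompact spaces were raised by Engli\v{s} \cite{En06}. The answers on $\C^n$ that we know of assume radial symmetry. Miles and Williamson \cite{MW86} proved the R\'enyi--Vincze conjecture, which covers $n=1$, and Cuccu and Loi \cite{CuL07} treated radial weights in higher dimensions. On the transport side, Gvalani and Koch \cite{GK25} obtained local estimates for entropic plans above the length scale of the noise, under a smallness assumption.

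Our first result is the full analogue of the J\"orgens--Calabi--Pogorelov theorem.

\begin{thm}\label{thm:A}
Let $n\ge1$ and $\rho>0$. The Schr\"odinger potentials for $\mu=\rho\,dx$ are, up to null sets, exactly the functions
\begin{align*}
\vp(x)=\tfrac12\la Ax,x\ra+\la b,x\ra+c,
\end{align*}
where $A$ is symmetric and positive definite with $\det A=\rho$, $b\in\R^n$ and $c\in\R$.
\end{thm}

The classification does not depend on any symmetry of $\mu$. We call $\mu$ \emph{uniformly spread with density $\rho$} if it can be transported to $\rho\,dx$ by moving mass a bounded distance (Definition \ref{def:us}). This class contains all nonzero locally finite periodic measures and all bounded perturbations of a lattice. For such $\mu$, every Schr\"odinger potential has a canonical smooth convex representative (Lemma \ref{lem:rep}), which we always use.

\begin{thm}\label{thm:B}
Let $\mu$ be uniformly spread with density $\rho$.
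\begin{enumerate}[label=(\roman*)]
\item For every Schr\"odinger potential $\vp$ there is a symmetric positive definite matrix $A$ with $\det A=\rho$ such that
\begin{align*}
\vp(x)=\tfrac12\la Ax,x\ra+O(|x|^{2-\alpha})\quad\text{as }|x|\to\infty,\qquad \alpha=\alpha(n)>0.
\end{align*}
\item Every such matrix comes from a Schr\"odinger potential, which is unique up to the addition of an affine function.
\item If $\mu$ is invariant under a lattice $\Lambda$, then $\vp-\frac12\la Ax,x\ra$ is the sum of a linear function and a $\Lambda$-periodic function.
\end{enumerate}
\end{thm}

Equation \eqref{eq:S} is nonlocal, and at the outset nothing is known about the range of its kernel or the shape of the sublevel sets of $\vp$. The first step of the proof compares $\vp$, on each large section, with the solution of $\det\na^2u=\rho$ that has the same boundary values (Proposition \ref{prop:comp}). The comparison rests on a count of transported mass, so it applies to singular $\mu$ and to arbitrarily eccentric sections. We then compare successive sections, following the scheme of Caffarelli \cite{Ca90}, Caffarelli--Li \cite{CL03} and Jian--Wang \cite{JW07}. This gives (i), with an estimate that is uniform in the base point.

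For uniqueness, we localize the convexity argument used for finite mass. This gives a Caccioppoli inequality in which the relative entropy of the two conditional laws takes the place of the energy density (Lemma \ref{lem:cacc}). It follows that the difference of the two dual potentials is almost harmonic at large scales. We conclude by the compactness method of Avellaneda and Lin \cite{AL87}. Harmonic approximation was introduced for optimal transport by Goldman and Otto \cite{GO20}, and for its entropic version in \cite{GK25}.

We record two consequences. The first settles the uniqueness question for balanced weights on $\C^n$ in the translation invariant case; weights without this symmetry are not treated here. The second is a version of the R\'enyi--Vincze characterization for Laurent series in several variables, in which theta functions replace the exponential function.

\begin{cor}\label{cor:C}
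\begin{enumerate}[label=(\roman*)]
\item Let $\vp:\R^n\to\R$ be continuous, and let $K$ be the Bergman kernel of the entire functions in $L^2(\C^n,e^{-\vp(\mathrm{Re}\,z)})$. If $K(z,z)e^{-\vp(\mathrm{Re}\,z)}$ is a positive constant, then $\vp$ is a strictly convex quadratic polynomial.
\item Let $a_m>0$ for $m\in\Z^n$, let $\Theta(y)=\sum_m a_me^{\la m,y\ra}\in(0,\infty]$, and let $V>0$. Then
\begin{align*}
\int_{\R^n}\frac{a_me^{\la m,y\ra}}{\Theta(y)}\,dy=V\qquad\text{for all }m\in\Z^n
\end{align*}
if and only if $a_m=\exp(-\frac12\la Am,m\ra-\la b,m\ra-c)$ with $A$ positive definite and $\det A=V$.
\end{enumerate}
\end{cor}

Section 2 collects basic properties of Schr\"odinger potentials and the classical results that we use. Section 3 contains the comparison on sections and the construction of the matrix $A$. Section 4 proves existence and uniqueness, and deduces the results above.

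\section{Schr\"odinger potentials and convex sets}

\subsection{Uniformly spread measures}

We write $|E|$ for the Lebesgue measure of $E$, $B_r(x)$ for the open Euclidean ball, and $B_r=B_r(0)$. The following terminology comes from Laczkovich \cite{La92}.

\begin{defn}[Uniformly spread measure]\label{def:us}
A Borel measure $\mu$ on $\R^n$ is \emph{uniformly spread}, with density $\rho>0$ and constant $d\ge1$, if some Borel measure on $\{(x,x'):|x-x'|<d\}$ has first marginal $\mu$ and second marginal $\rho\,dx'$.
\end{defn}

For such a measure and every Borel set $E$,
\begin{align}\label{eq:us}
\mu(E)\le\rho\,|E+B_d|,\qquad \rho\,|E|\le\mu(E+B_d).
\end{align}
In particular, $\rho|B_d|\le\mu(B_{2d}(x))\le\rho|B_{3d}|$ for all $x$.

\begin{exmp}
A nonzero locally finite periodic measure is uniformly spread: couple it with $\rho\,dx$ inside each translate of a fundamental parallelepiped. The same holds for $\sum_{m\in\Z^n}\delta_{x_m}$ if $\sup|x_m-m|<\infty$.
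\end{exmp}

From now on $\mu$ is uniformly spread, and \emph{potential} means Schr\"odinger potential.

\begin{lem}\label{lem:rep}
After a change on a $\mu$-null set, a potential $\vp$ satisfies \eqref{eq:S} at every point. It is then smooth, and $\na^2\vp>0$.
\end{lem}

\begin{proof}
The function $\Phi(x)=\log\int e^{\la x,y\ra-\psi(y)}dy$ is convex, and it is finite on a set of full $\mu$-measure. This set meets every ball of radius $2d$, so its convex hull is $\R^n$. Hence $\Phi$ is finite everywhere, and we replace $\vp$ by $\Phi$. A finite log-Laplace transform is smooth. Its Hessian is here the covariance matrix of an absolutely continuous probability measure.
\end{proof}

We call $\psi$ the \emph{dual} of $\vp$ and set $D=\{\psi<\infty\}$. For $x\in\R^n$ and $y\in D$, the measures
\begin{align*}
dq_x(y)=e^{\la x,y\ra-\vp(x)-\psi(y)}\,dy,\qquad dp_y(x)=e^{\la x,y\ra-\vp(x)-\psi(y)}\,d\mu(x)
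\end{align*}
have mass one. By Fubini's theorem, for all Borel sets $E$,
\begin{align}\label{eq:marg}
\int_Dp_y(E)\,dy=\mu(E),\qquad \int_{\R^n}q_x(E)\,d\mu(x)=|E\cap D|.
\end{align}

The equation has two symmetries, both checked by substitution.
\begin{enumerate}[label=(S\arabic*)]
\item The function $\vp+\la b,\cdot\ra+c$ is a potential for $\mu$, with dual $\psi(\cdot-b)-c$.
\item If $B$ is invertible, then $\vp\circ B^{-1}$ is a potential for $|\det B|^{-1}B_*\mu$. This measure is uniformly spread with density $\rho|\det B|^{-2}$.
\end{enumerate}
By (S2) it is enough to prove Theorem \ref{thm:B} for $\rho=1$. We assume $\rho=1$ until the final deductions in Section 4.

We also need a standard transport--entropy inequality; see \cite{BG99}. Write $H(p'|p)=\int\log(dp'/dp)\,dp'$.

\begin{lem}\label{lem:T1}
Let $p$ be a probability measure on $\R^n$ with $\int e^{c_0|x-m|^2}dp\le C_0$ for some $m\in\R^n$ and $c_0>0$. Then, for every probability measure $p'\ll p$ with finite first moment and every Lipschitz function $G$,
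\begin{align*}
\Big|\int G\,d(p'-p)\Big|\le C(c_0,C_0)\,\mathrm{Lip}(G)\,H(p'|p)^{1/2}.
\end{align*}
\end{lem}

\begin{proof}
Assume $\mathrm{Lip}(G)=1$ and $\int G\,dp=0$. Under $p$, the variable $G$ is centered and sub-Gaussian, so $\log\int e^{\lambda G}dp\le C\lambda^2$ for all $\lambda\in\R$. Jensen's inequality gives $\lambda\int G\,dp'\le H(p'|p)+C\lambda^2$. Now optimize in $\lambda$.
\end{proof}

\subsection{The Monge--Amp\`ere equation on convex sets}

Let $Z\subset\R^n$ be a nonempty bounded open convex set. By John's lemma there are a point $z_0$ and a norm $\|\cdot\|$, given by an inner product, such that
\begin{align*}
\{\|x-z_0\|<1\}\subset Z\subset\{\|x-z_0\|<n\}.
\end{align*}
Let $r=r(Z)$ be the shortest Euclidean semiaxis of the unit ball of $\|\cdot\|$, and put $\tau=|Z|^{2/n}$. Then
\begin{align}\label{eq:r}
\|\xi\|\le|\xi|/r,\qquad \tau\ge c(n)r^2.
\end{align}
Denote by $Z_\sigma$ the set of points of $Z$ whose $\|\cdot\|$-distance to $\partial Z$ exceeds $\sigma$. Comparing with the dilates of $Z$ about $z_0$ by the factors $1\pm\sigma$, we find that for $0<\sigma\le1$,
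\begin{align}\label{eq:layer}
\big|\{x\in\R^n:\mathrm{dist}_{\|\cdot\|}(x,\partial Z)\le\sigma\}\big|\le C(n)\,\sigma|Z|.
\end{align}

The next theorem combines the solution of the Dirichlet problem, Alexandrov's estimate, and the interior estimates of Pogorelov and Calabi. See \cite{CY77} and the books \cite{Fi17,Gu16}. The form stated here follows from the normalized case by a linear change of variables.

\begin{thm}\label{thm:MA}
There is a unique convex function $u=u_Z\in C(\overline Z)\cap C^\infty(Z)$ with $\det\na^2u=1$ in $Z$ and $u=0$ on $\partial Z$. With $C=C(n)$ and $C_\sigma=C(n,\sigma)$, it satisfies:
\begin{enumerate}[label=(\roman*)]
\item $C^{-1}\tau\le-\min u\le C\tau$;
\item $|u(x)-u(x')|\le C\tau\|x-x'\|^{1/n}$ on $\overline Z$;
\item $C_\sigma^{-1}\tau\|\xi\|^2\le\na^2u(\xi,\xi)\le C_\sigma\tau\|\xi\|^2$ and $|\na^3u(\xi,\xi,\xi)|\le C_\sigma\tau\|\xi\|^3$ on $Z_\sigma$.
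\end{enumerate}
\end{thm}

\section{Geometry of Schr\"odinger potentials}

In this section constants depend only on $n$ and $d$, unless we say otherwise. We write $a\sim b$ if $C^{-1}a\le b\le Ca$, and we set
\begin{align*}
\beta=\frac1{6n^2},\qquad \alpha=\frac\beta6.
\end{align*}

\subsection{Comparison on sections}

A \emph{section} of a potential $\vp$ is a set $Z=\{\vp<\ell+t\}$, where $t>0$ and $\ell$ is the affine function tangent to $\vp$ at some point. Sections are bounded, since $\vp-\ell$ is strictly convex and attains its minimum.

\begin{prop}\label{prop:comp}
There is $r_0=r_0(n,d)$ such that every section $Z=\{\vp<\ell+t\}$ with $r=r(Z)\ge r_0$ satisfies
\begin{align*}
\sup_Z|\vp-\ell-t-u_Z|\le Cr^{-\beta}(t+\tau).
\end{align*}
\end{prop}

\begin{proof}
By (S1) we may assume $\ell=0$. Put
\begin{align*}
v=\vp-t,\qquad T=t+\tau,\qquad \eta=r^{-1/2},\qquad \delta=\eta^{1/3}.
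\end{align*}
Thus $-t\le v\le0$ on $\overline Z$ and $v=0$ on $\partial Z$. Below, $U$ is one of the two functions $(1\pm\delta)u_Z$.

The functions $v$ and $U$ are convex and bounded by $CT$ on $Z$. Hence they are $CT/\eta$-Lipschitz on $Z_{\eta/2}$ for the norm $\|\cdot\|$. If $|\xi|<2d$ and $r_0$ is large, then $\|\xi\|\le2d\eta^2\le\eta/2$. So there is $C_1\ge1$ such that $L:=C_1\eta T$ satisfies
\begin{align}\label{eq:lip}
|v(x+\xi)-v(x)|+|U(x+\xi)-U(x)|+|\la\na U(x),\xi\ra|\le\frac L2
\qquad(x\in Z_\eta,\ |\xi|<2d).
\end{align}
By \eqref{eq:r} we have $\eta\ge c\tau^{-1/4}$ and $L\ge c\tau^{3/4}$, and $\tau$ is large when $r_0$ is large. For any given constant $C$, we can therefore choose $r_0$ so that
\begin{align}\label{eq:small}
L\ge1,\qquad C|Z|e^{-L/4}\le\eta.
\end{align}

\emph{Step 1: the set where $v$ lies below the barrier.} Let $U=(1+\delta)u_Z$. For $s\ge0$, put $E_s=\{x\in Z:U-v>s\}$ and $m(s)=|E_s|/|Z|$. We claim that
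\begin{align}\label{eq:iter}
(1+\delta)\,m(s+2L)\le m(s)+C\eta.
\end{align}
Take $x\in E_{s+2L}\cap Z_\eta$ and $y=\na U(x)$. Consider the convex function
\begin{align*}
g(x')=v(x')-v(x)-\la y,x'-x\ra,\qquad x'\in\R^n,
\end{align*}
and the set $W=\{g<L\}$. If $x'\in\overline Z\setminus E_{s+L}$, then
\begin{align*}
v(x')\ge U(x')-s-L\ge U(x)+\la y,x'-x\ra-s-L>v(x)+\la y,x'-x\ra+L.
\end{align*}
So the convex set $W$ contains $x$ and misses $\partial Z$, and $W\subset E_{s+L}$. By \eqref{eq:lip}, $g\le L/2$ on $B_{2d}(x)$. Hence
\begin{align*}
B_{2d}(x)\subset W,\qquad \int e^{-g}\,d\mu\ge|B_d|\,e^{-L/2}.
\end{align*}
Since $g(x)=0$, convexity gives $\{g<(j+1)L\}\subset x+(j+1)(W-x)$ for $j\ge1$. By \eqref{eq:us}, this set has $\mu$-measure at most $(j+2)^n|Z|$. Therefore
\begin{align*}
\int_{\R^n\setminus W}e^{-g}\,d\mu\le\sum_{j\ge1}(j+2)^n|Z|e^{-jL}\le C|Z|e^{-L}.
\end{align*}
In particular $y\in D$. The measure $p_y$ is proportional to $e^{-g}\mu$, so \eqref{eq:small} gives $p_y(E_{s+L})\ge1-\eta$. The map $\na U$ is injective with Jacobian $(1+\delta)^n$, and \eqref{eq:marg} yields
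\begin{align*}
(1-\eta)(1+\delta)\,|E_{s+2L}\cap Z_\eta|\le\mu(E_{s+L})\le|E_{s+L}+B_d|.
\end{align*}
By \eqref{eq:lip}, $(E_{s+L}\cap Z_\eta)+B_d\subset E_s$. The parts near $\partial Z$ have volume at most $C\eta|Z|$ by \eqref{eq:layer}. This proves \eqref{eq:iter}.

\emph{Step 2: the set where $v$ lies above the barrier.} Now let $U=(1-\delta)u_Z$, $E_s=\{x\in Z:v-U>s\}$ and $m(s)=|E_s|/|Z|$. We claim that \eqref{eq:iter} holds again. Take $x\in E_{s+L}\cap Z_\eta$. For $y\in\R^n$ define the concave function
\begin{align*}
f_y(x')=\la y,x'-x\ra-v(x')+v(x),
\end{align*}
and let $Y=\{y:\max_{\overline Z}f_y\le L\}$. Equation \eqref{eq:S} at $x'$ says that $\int e^{f_y(x')}dq_x(y)=1$. Hence
\begin{align}\label{eq:mean}
\int\Big(\int_Ze^{f_y(x')}\,dx'\Big)dq_x(y)=|Z|.
\end{align}
Suppose $y\notin Y$, and pick $x^*\in\overline Z$ with $f_y(x^*)>L$. For $\xi\in B_d$ with $\la y,\xi\ra\ge0$, we have $f_y(x+\xi)\ge-L/2$ by \eqref{eq:lip}. So $f_y\ge L/4$ at the midpoint of $x^*$ and $x+\xi$. The inner integral in \eqref{eq:mean} is then at least $2^{-n-1}|B_d|e^{L/4}$. By \eqref{eq:small}, it follows that $q_x(Y)\ge1-\eta$.

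For $y\in Y$, let $x'$ minimize $U-\la y,\cdot\ra$ on $\overline Z$. Then
\begin{align*}
v(x')\ge v(x)+\la y,x'-x\ra-L\ge v(x)+U(x')-U(x)-L>U(x')+s.
\end{align*}
Thus $x'\notin\partial Z$, $x'\in E_s$ and $y=\na U(x')$. We have shown that $q_x(\na U(E_s))\ge1-\eta$. By \eqref{eq:marg},
\begin{align*}
(1-\eta)\,\mu(E_{s+L}\cap Z_\eta)\le|\na U(E_s)|\le(1-\delta)|E_s|.
\end{align*}
Also $|E_{s+2L}\cap Z_{2\eta}|\le\mu(E_{s+L}\cap Z_\eta)$, by \eqref{eq:lip} and \eqref{eq:us}. Together with \eqref{eq:layer}, this gives \eqref{eq:iter}.

\emph{Step 3: pointwise bounds.} In either case, iterate \eqref{eq:iter} $j=\lceil\eta^{-1/2}\rceil$ times. With $s_*=2jL\le C\eta^{1/2}T$, we obtain
\begin{align}\label{eq:ms}
m(s_*)\le(1+\delta)^{-j}+C\eta/\delta\le C\eta^{1/2}.
\end{align}
Let $M$ be the maximum over $\overline Z$ of $U-v$ in the first case, and of $v-U$ in the second. Let it be attained at $x^*$. We have $M\le CT$. Suppose that $M>2s_*$, and set $\lambda=c(M/T)^n$. By Theorem \ref{thm:MA}(ii), we can choose $c$ so that $\lambda\le1$, $\lambda t\le M/4$, and $U$ changes by at most $M/4$ over $\|\cdot\|$-distance $2n\lambda$.

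In the first case, $v\le v(x^*)+\lambda t$ on $(1-\lambda)x^*+\lambda Z$ by convexity. Hence $U-v\ge M/2$ on this set. In the second case $U(x^*)\le-M$, so the $\|\cdot\|$-ball of radius $\lambda$ about $x^*$ lies in $Z$. On half of this ball $v\ge v(x^*)$, and there $v-U\ge M/2$.

In both cases $m(s_*)\ge c\lambda^n$, and \eqref{eq:ms} gives $M\le CT\eta^{1/(2n^2)}$. The same bound holds if $M\le2s_*$. Since $|U-u_Z|\le C\delta\tau$, we conclude that $|v-u_Z|\le CT\eta^{1/(3n^2)}=CTr^{-\beta}$.
\end{proof}

\subsection{The asymptotic matrix}

\begin{prop}\label{prop:A}
For every potential $\vp$ there is a symmetric positive definite matrix $A$ with $\det A=1$ such that, for all $x,z\in\R^n$,
\begin{align}\label{eq:unif}
\Big|\vp(x+z)-\vp(x)-\la\na\vp(x),z\ra-\tfrac12\la Az,z\ra\Big|\le C(1+|z|)^{2-\alpha}.
\end{align}
Here $C$ depends only on $n$, $d$ and $A$.
\end{prop}

We call $A$ the \emph{asymptotic matrix} of $\vp$.

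\begin{proof}
Fix $x$. Let $\ell$ be tangent to $\vp$ at $x$, and put $F(z)=(\vp-\ell)(x+z)\ge0$. For $k\in\Z$, consider the section $Z^k=\{\vp<\ell+4^k\}$, with associated $\|\cdot\|_k$, $r_k$, $\tau_k$ and $u_k$. Set $\ep_k=r_k^{-\beta}$. Convexity gives
\begin{align*}
Z^k\subset Z^{k+1}\subset x+4(Z^k-x),
\end{align*}
so $\|\cdot\|_k\sim\|\cdot\|_{k+1}$ and $r_k\sim r_{k+1}$. The sections exhaust $\R^n$ as $k\to\infty$, and shrink to $x$ as $k\to-\infty$. Hence there is a least integer $k_0$ such that $r_k\ge r_0$ for all $k\ge k_0$, and it satisfies $r_{k_0}\le Cr_0$. Here $r_0=r_0(n,d)$ is taken large enough for the steps below.

Let $k\ge k_0$. Comparing minima in Proposition \ref{prop:comp} and using Theorem \ref{thm:MA}(i), we get $\tau_k\sim4^k$ and $u_k(x)\le-4^k/2$. By Theorem \ref{thm:MA}(ii), $x\in(Z^k)_{2\sigma}$ for some $\sigma=\sigma(n)>0$. Define
\begin{align*}
A_k=\na^2u_k(x),\qquad |z|_k=2^{-k}\la A_kz,z\ra^{1/2}.
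\end{align*}
Then $\det A_k=1$. Theorem \ref{thm:MA}(iii) gives $|z|_k\sim\|z\|_k$, and therefore
\begin{align}\label{eq:rk}
r_k\sim2^k|A_k|^{-1/2},
\end{align}
where $|A_k|$ is the operator norm. Put $b_k=4^{-k}\na u_k(x)$. By Taylor's formula and Proposition \ref{prop:comp},
\begin{align*}
\big|4^{-k}F(z)-\la b_k,z\ra-\tfrac12|z|_k^2\big|\le C(\ep_k+|z|_k^3)\qquad(|z|_k\le c).
\end{align*}
Apply this on $\{|z|_k=\ep_k^{1/2}\}$ and use $F\ge0$. We find $|\la b_k,z\ra|\le C\ep_k^{1/2}|z|_k$ for all $z$. Thus
\begin{align}\label{eq:taylor}
\big|F(z)-\tfrac12\la A_kz,z\ra\big|\le C4^k\big(\ep_k+\ep_k^{1/2}|z|_k+|z|_k^3\big)\qquad(|z|_k\le c).
\end{align}
Now use \eqref{eq:taylor} for both $k$ and $k+1$ on $\{|z|_k=\ep_k^{1/3}\}$. By homogeneity,
\begin{align}\label{eq:Ak}
(1-C\ep_k^{1/6})A_k\le A_{k+1}\le(1+C\ep_k^{1/6})A_k.
\end{align}
We may assume $C\ep_k^{1/6}\le1/2$. Then the right-hand side of \eqref{eq:rk} grows by a factor of at least $3/2$ at each step, so $\sum_{j\ge k}\ep_j^{1/6}\le C\ep_k^{1/6}$. By \eqref{eq:Ak}, the matrices $A_k$ converge to a positive definite matrix $A$ with $\det A=1$, and
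\begin{align}\label{eq:AkA}
A_k\sim A,\qquad |\la(A_k-A)z,z\ra|\le C\ep_k^{1/6}\la Az,z\ra\qquad(k\ge k_0).
\end{align}

For the rest of the proof, constants may also depend on $A$. By \eqref{eq:rk} and \eqref{eq:AkA}, we have $r_k\sim2^k$ for $k\ge k_0$. In particular $2^{k_0}\le C$. Given $z$ with $|z|\ge C_2$, where $C_2$ is large, choose $k$ with
\begin{align*}
2^{(1-\beta/3)k}\le|z|<2^{(1-\beta/3)(k+1)}.
\end{align*}
Then $k\ge k_0$ and $|z|_k\sim2^{-\beta k/3}\sim\ep_k^{1/3}$. So \eqref{eq:taylor} and \eqref{eq:AkA} give
\begin{align*}
\big|F(z)-\tfrac12\la Az,z\ra\big|\le C\ep_k^{1/6}|z|^2\le C|z|^{2-\alpha}.
\end{align*}
For $|z|\le C_2$, convexity gives $0\le F(z)\le C$. This proves \eqref{eq:unif} at the point $x$. It also shows that $\vp(z)=\frac12\la Az,z\ra+o(|z|^2)$. Hence $A$ does not depend on $x$, and neither does the constant.
\end{proof}

\begin{cor}\label{cor:dual}
The dual $\psi$ is finite and smooth on $\R^n$. With constants depending only on $n$, $d$ and $A$,
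\begin{align}
\int e^{c|x-\na\psi(y)|^2}\,dp_y(x)&\le C,\label{eq:subg}\\
|\na\psi(y)-\na\psi(y')-A^{-1}(y-y')|&\le C(1+|y-y'|)^{1-\alpha}.\label{eq:gradpsi}
\end{align}
\end{cor}

\begin{proof}
Let $w=\vp-\frac12\la A\cdot,\cdot\ra$ and $R=1+|x-x'|$. By \eqref{eq:unif}, the affine functions tangent to $w$ at $x$ and at $x'$ differ by at most $CR^{2-\alpha}$ on $B_R(x)$. Hence
\begin{align}\label{eq:gradphi}
|\na\vp(x)-\na\vp(x')-A(x-x')|\le C(1+|x-x'|)^{1-\alpha}.
\end{align}
Since $\vp$ grows quadratically, $\psi$ is finite and smooth, and $\na\vp$ has an inverse $\xi:\R^n\to\R^n$. The measure $p_y$ is proportional to $e^{-g}\mu$, where $g(x)=\vp(x)-\vp(\xi(y))-\la y,x-\xi(y)\ra$. By \eqref{eq:unif},
\begin{align*}
c|x-\xi(y)|^2-C\le g(x)\le C|x-\xi(y)|^2+C.
\end{align*}
Balls of radius $2d$ have $\mu$-measure comparable to $1$, so $\int e^{c'|x-\xi(y)|^2}dp_y\le C$. As $\na\psi(y)$ is the mean of $p_y$, we get $|\na\psi-\xi|\le C$ and \eqref{eq:subg}. Finally, \eqref{eq:gradphi} at $x=\xi(y)$, $x'=\xi(y')$ shows first that $1+|x-x'|\le C(1+|y-y'|)$, and then gives \eqref{eq:gradpsi}.
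\end{proof}

\section{Proof of the main theorems}

Fix a positive definite matrix $A$ with $\det A=1$. By (S2) with $B=A^{1/2}$, we may assume that $A=I$.

\subsection{Existence of solutions}

We use the following classical fact \cite{Fo40,Be60}; see also \cite{Be20}. Let $\kappa$ be a positive continuous function on $X\times X$, where $X$ is a compact metric space. Let $\mu_1,\mu_2$ be measures on $X$ of the same finite positive mass. Then there are positive continuous functions $f,g$ on $X$ such that, for all $x,y\in X$,
\begin{align}\label{eq:fortet}
f(x)\int\kappa(x,\cdot)\,g\,d\mu_2=1,\qquad g(y)\int\kappa(\cdot,y)\,f\,d\mu_1=1.
\end{align}

\begin{prop}\label{prop:exist}
There is a potential for $\mu$ with asymptotic matrix $I$. If $\mu$ is $\Lambda$-periodic, it can be chosen so that $\vp-|x|^2/2$ is $\Lambda$-periodic.
\end{prop}

\begin{proof}
First let $\mu$ be $\Lambda$-periodic. By \eqref{eq:us} on large balls, the measures induced by $\mu$ and $dy$ on $X=\R^n/\Lambda$ have the same mass. Apply \eqref{eq:fortet} to them, with $\kappa(x,y)=\sum_{e\in\Lambda}\exp(-|x-y+e|^2/2)$. Then $\vp=|x|^2/2-\log f$ and $\psi=|y|^2/2-\log g$ solve \eqref{eq:S}.

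In general, take the coupling in Definition \ref{def:us} and restrict it to $x'\in[-j,j)^n$. Sum the diagonal translates of this restriction by $2j\Z^n$, and let $\mu_j$ be the first marginal of the sum. Then $\mu_j$ is periodic and uniformly spread with density $1$ and the same constant $d$. It agrees with $\mu$ on $(-j+d,j-d)^n$.

Let $\vp_j$ be a potential for $\mu_j$ with asymptotic matrix $I$, normalized by $\vp_j(0)=0$ and $\na\vp_j(0)=0$. By Proposition \ref{prop:A},
\begin{align*}
\big|\vp_j(x)-|x|^2/2\big|\le C(1+|x|)^{2-\alpha}
\end{align*}
with $C$ independent of $j$. A subsequence of these convex functions converges locally uniformly to a function $\vp$ with the same bound. The masses $\mu_j(B_{2d}(x))$ are uniformly bounded, so the duals $\psi_j$ converge pointwise to $\psi=\log\int e^{\la x,\cdot\ra-\vp}d\mu$. Restricting the integral that defines $\psi_j(y)$ to $B_{2d}(y)$ gives $\psi_j(y)\ge|y|^2/4-C$. Dominated convergence now shows that $\vp$ satisfies \eqref{eq:S}.
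\end{proof}

\subsection{Uniqueness of solutions}

Let $\vp_1,\vp_2$ be potentials for $\mu$ with asymptotic matrix $I$, and let $\psi_1,\psi_2$ be their duals. \emph{Assume that $\vp_1-\vp_2$ is not affine.} We will reach a contradiction. Constants may now depend on $\mu$, $\vp_1$ and $\vp_2$, but not on the scale $R\ge1$. By \eqref{eq:gradpsi},
\begin{align}\label{eq:psii}
|\na\psi_i(y)-y|\le C(1+|y|)^{1-\alpha}.
\end{align}

\begin{defn}[Excess]
Let $N=n+2$ and $\omega_R(y)=(1+|y|^2/R^2)^{-N}$. For $b\in\R^n$ and $a\in\R$, put $k_{b,a}(y)=\psi_1(y)-\psi_2(y-b)+a$. The \emph{excess} at scale $R$ is
\begin{align*}
\cE(R)=\inf_{b,a}\Big(R^{-n}\int\omega_R\,k_{b,a}^2\,dy\Big)^{1/2}.
\end{align*}
\end{defn}

\begin{lem}\label{lem:excess}
The infimum is attained, and every minimizer satisfies $|b|\le CR^{1-\alpha}$ and $|a|\le CR^2$. Moreover,
\begin{align}\label{eq:Ebounds}
cR^{-n/2}\le\cE(R)\le CR^{2-\alpha}.
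\end{align}
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:psii}, with $b=0$ and $a=0$. By \eqref{eq:gradpsi} and \eqref{eq:psii},
\begin{align*}
|\na k_{b,a}(y)-b|\le C(1+|y|)^{1-\alpha}+C(1+|b|)^{1-\alpha}.
\end{align*}
Suppose $|b|\ge C'R^{1-\alpha}$ with $C'$ large. Then the derivative of $k_{b,a}$ in the direction $b/|b|$ is at least $|b|/2$ on $B_R$. The quantity being minimized is therefore at least $cR|b|$, which exceeds twice the upper bound. So we may restrict to $|b|\le C'R^{1-\alpha}$. For such $b$ we have $|k_{b,a}-a|\le CR^2$ on $B_R$, so we may also restrict to $|a|\le CR^2$. Hence the infimum is attained.

If $\cE(1)=0$, then $\psi_1=\psi_2(\cdot-b)-a$ for some $b$ and $a$, and \eqref{eq:S} gives $\vp_1=\vp_2+\la b,\cdot\ra+a$. So $\cE(1)>0$. The lower bound follows because $\omega_R\ge\omega_1$.
\end{proof}

Fix a large $R$ and a minimizer $(b,a)$. By (S1), $\tilde\vp=\vp_2+\la b,\cdot\ra+a$ is a potential, with dual $\tilde\psi=\psi_2(\cdot-b)-a$. Write
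\begin{align*}
h=\vp_1-\tilde\vp,\qquad k=\psi_1-\tilde\psi=k_{b,a},\qquad s=s(y)=R+|y|.
\end{align*}
By Proposition \ref{prop:A}, \eqref{eq:psii} and Lemma \ref{lem:excess},
\begin{align}\label{eq:rough}
|h(x)|\le C(R+|x|)^2,\quad |k(y)|\le Cs^2,\quad |\na\psi_1(y)-y|+|\na\tilde\psi(y)-y|\le Cs^{1-\alpha}.
\end{align}
Let $p_y$ and $\tilde p_y$ be the conditional laws of $\vp_1$ and $\tilde\vp$, and put $\lambda_y=\tilde p_y-p_y$. Then $\int x\,d\lambda_y=-\na k(y)$. By \eqref{eq:marg},
\begin{align}\label{eq:cons}
\int\Big(\int G\,d\lambda_y\Big)dy=0\qquad\text{for all }G\in L^1(\mu).
\end{align}
Since $d\tilde p_y/dp_y=e^{h(x)+k(y)}$, the measure $(h+k(y))\lambda_y$ is nonnegative. Its mass is
\begin{align*}
J(y):=\int(h(x)+k(y))\,d\lambda_y(x)=H(\tilde p_y|p_y)+H(p_y|\tilde p_y).
\end{align*}
By \eqref{eq:subg}, \eqref{eq:rough} and Lemma \ref{lem:T1},
\begin{align}\label{eq:gradk}
J(y)\le Cs^2,\qquad |\na k(y)|^2\le CJ(y).
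\end{align}

Let $\Omega_y$ be the closed ball with center $y$ and radius $s^{1-\alpha/2}$. For large $R$ this radius is at most $s/2$. The means of $p_y$ and $\tilde p_y$ are within $Cs^{1-\alpha}$ of $y$, and $2-\alpha>1$. So \eqref{eq:subg} gives
\begin{align}\label{eq:tail}
\int_{\R^n\setminus\Omega_y}(s+|x|)^2\,d(p_y+\tilde p_y)\le Ce^{-s}.
\end{align}
Suppose that $|G(x)|\le M(s+|x|)^2$ on $\R^n$. Apply Lemma \ref{lem:T1} to the composition of $G$ with the nearest point projection onto $\Omega_y$, and bound the remainder by \eqref{eq:tail}. This gives
\begin{align}\label{eq:locT1}
\Big|\int G\,d\lambda_y\Big|\le C\,\mathrm{Lip}(G|_{\Omega_y})\,J(y)^{1/2}+CMe^{-s}.
\end{align}

\begin{lem}[Caccioppoli inequality]\label{lem:cacc}
For all large $R$,
\begin{align*}
\int\omega_R\,J\,dy\le CR^{n-2}\cE(R)^2.
\end{align*}
\end{lem}

\begin{proof}
The function $G=\omega_Rh$ belongs to $L^1(\mu)$, since $2N>n+2$. For this $G$, \eqref{eq:cons} reads
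\begin{align}\label{eq:id}
\iint\omega_R(x)\,(h(x)+k(y))\,d\lambda_y(x)\,dy=\int k(y)\Big(\int\omega_R\,d\lambda_y\Big)dy.
\end{align}
For $x\in\Omega_y$ we have $\omega_R(x)\sim\omega_R(y)$ and $|\na\omega_R(x)|\le CR^{-1}\omega_R(y)$. By nonnegativity and \eqref{eq:tail}, the inner integral on the left of \eqref{eq:id} is at least $c\,\omega_R(y)J(y)-Ce^{-s}$. By \eqref{eq:locT1}, the inner integral on the right is at most $CR^{-1}\omega_R(y)J(y)^{1/2}+Ce^{-s}$ in absolute value. Hence
\begin{align*}
\int\omega_RJ\,dy\le\frac CR\int\omega_R\,|k|\,J^{1/2}\,dy+Ce^{-R/2}.
\end{align*}
These integrals are finite by \eqref{eq:rough} and \eqref{eq:gradk}. Young's inequality gives the claim with an extra term $Ce^{-R/2}$, which is absorbed by the lower bound in \eqref{eq:Ebounds}.
\end{proof}

\begin{lem}[Almost harmonicity]\label{lem:harm}
Let $\hat k_R(z)=k(Rz)/\cE(R)$. For all large $R$,
\begin{align*}
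\int\omega_1\hat k_R^2\,dz=1,\qquad \int\omega_1|\na\hat k_R|^2\,dz\le C.
\end{align*}
Moreover, $\int\la\na\chi,\na\hat k_R\ra\,dz\to0$ as $R\to\infty$, for every $\chi\in C_c^\infty(B_1)$.
\end{lem}

\begin{proof}
The first identity is the definition of $\cE(R)$. The gradient bound follows from \eqref{eq:gradk} and Lemma \ref{lem:cacc}. For the last assertion, set
\begin{align*}
G(x)=R\chi(x/R),\qquad G_y(x)=G(x)-\la\na\chi(y/R),x\ra.
\end{align*}
Since $\int x\,d\lambda_y=-\na k(y)$, identity \eqref{eq:cons} gives
\begin{align*}
\int\la\na\chi(y/R),\na k(y)\ra\,dy=\int\Big(\int G_y\,d\lambda_y\Big)dy.
\end{align*}
If $|y|>4R$, then $G_y$ vanishes on $\Omega_y$. If $|y|\le4R$ and $x\in\Omega_y$, then
\begin{align*}
|\na G_y(x)|=|\na\chi(x/R)-\na\chi(y/R)|\le C_\chi R^{-\alpha/2}.
\end{align*}
By \eqref{eq:locT1}, Lemma \ref{lem:cacc} and \eqref{eq:Ebounds},
\begin{align*}
\Big|\int\la\na\chi(y/R),\na k\ra\,dy\Big|\le C_\chi R^{-\alpha/2}\int_{B_{4R}}J^{1/2}\,dy+C_\chi e^{-R/2}\le C_\chi R^{n-1-\alpha/2}\cE(R).
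\end{align*}
After rescaling, this says that $|\int\la\na\chi,\na\hat k_R\ra\,dz|\le C_\chi R^{-\alpha/2}$.
\end{proof}

\begin{lem}[Decay of the excess]\label{lem:decay}
There is $C_3=C_3(n)$ such that, for every $\theta\in(0,1/2)$,
\begin{align*}
\limsup_{R\to\infty}\frac{\cE(\theta R)}{\cE(R)}\le C_3\theta^2.
\end{align*}
\end{lem}

\begin{proof}
Take a sequence $R\to\infty$ that realizes the upper limit. By Lemma \ref{lem:harm} and Rellich's theorem, a subsequence of $\hat k_R$ converges in $L^2(B_1)$ to a harmonic function $f$ with $\|f\|_{L^2(B_1)}\le C(n)$. Let $P(z)=f(0)+\la\na f(0),z\ra$. Interior estimates give
\begin{align*}
|f(0)|+|\na f(0)|\le C(n),\qquad |f-P|\le C(n)|z|^2\quad\text{on }B_{1/2}.
\end{align*}

We remove $P$ by means of (S1). Put $b'=-R^{-1}\cE(R)\na f(0)$ and $a'=-\cE(R)f(0)$. Then $|b'|\le CR^{1-\alpha}$, and \eqref{eq:rough} gives
\begin{align*}
\tilde\psi(y)-\tilde\psi(y-b')=\int_0^1\la b',\na\tilde\psi(y-tb')\ra\,dt=\la b',y\ra+O(|b'|s^{1-\alpha}).
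\end{align*}
Hence the competitor $k'=k_{b+b',a+a'}=k+\tilde\psi-\tilde\psi(\cdot-b')+a'$ satisfies
\begin{align*}
\frac{k'(Rz)}{\cE(R)}=\hat k_R(z)-P(z)+O\big(R^{-\alpha}(1+|z|)\big).
\end{align*}
Using $k'$ in the definition of $\cE(\theta R)$, we obtain along the subsequence
\begin{align*}
\limsup\frac{\cE(\theta R)^2}{\cE(R)^2}\le\limsup\,\theta^{-n}\int\omega_\theta\,(\hat k_R-P)^2\,dz.
\end{align*}
In the limit, the ball $B_{1/2}$ contributes at most $C(n)\theta^{-n}\int\omega_\theta|z|^4dz\le C(n)\theta^4$, because $2N>n+4$. Outside $B_{1/2}$ we have $\omega_\theta\le C(n)\theta^{2N}\omega_1$. So that region contributes at most $C(n)\theta^{2N-n}\le C(n)\theta^4$.
\end{proof}

\begin{prop}\label{prop:uniq}
Two potentials for $\mu$ with the same asymptotic matrix differ by an affine function.
\end{prop}

\begin{proof}
If not, the preceding lemmas apply. Choose $\theta\in(0,1/2)$ with $C_3\theta^2<\theta^{2-\alpha/2}$. By Lemma \ref{lem:decay}, there is $R_0\ge1/\theta$ such that $\cE(\theta R)\le\theta^{2-\alpha/2}\cE(R)$ for all $R\ge R_0$. The upper bound in \eqref{eq:Ebounds} gives, for every $j\ge1$,
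\begin{align*}
\cE(R_0)\le\theta^{j(2-\alpha/2)}\cE(\theta^{-j}R_0)\le CR_0^{2-\alpha}\theta^{j\alpha/2}.
\end{align*}
Thus $\cE(R_0)=0$, which contradicts the lower bound in \eqref{eq:Ebounds}.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:B}}

After the reductions by (S2), part (i) is Proposition \ref{prop:A}, and part (ii) consists of Propositions \ref{prop:exist} and \ref{prop:uniq}. If $\mu$ is periodic, Proposition \ref{prop:exist} provides one potential for which $\vp-\frac12\la Ax,x\ra$ is periodic. By (ii), every other potential with matrix $A$ differs from it by an affine function. This proves (iii). \qed

\subsubsection*{Proof of Theorem \ref{thm:A}}

Let $\mu=\rho\,dx$, and let $\vp=\frac12\la Ax,x\ra$ with $A$ positive definite. Gaussian integration gives
\begin{align*}
e^{\psi(y)}=\rho\,(2\pi)^{n/2}(\det A)^{-1/2}e^{\la A^{-1}y,y\ra/2},\qquad
\int e^{\la x,y\ra-\psi(y)}\,dy=\frac{\det A}{\rho}\,e^{\vp(x)}.
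\end{align*}
So $\vp$ is a potential when $\det A=\rho$. By (S1) and Theorem \ref{thm:B}, the potentials are exactly these functions plus affine functions. \qed

\subsubsection*{Proof of Corollary \ref{cor:C}}

(i) Let $\psi_0(y)=\log\int e^{\la x,y\ra-\vp(x)}dx$. Taking the Fourier transform in $\mathrm{Im}\,z$, one writes the elements of the Bergman space as $F(z)=\int e^{\la z,y\ra/2}a(y)\,dy$, with $\|F\|^2=(4\pi)^n\int|a|^2e^{\psi_0}dy$. This gives the classical formula
\begin{align*}
K(z,z)=(4\pi)^{-n}\int e^{\la\mathrm{Re}\,z,\,y\ra-\psi_0(y)}\,dy.
\end{align*}
If $K(z,z)e^{-\vp(\mathrm{Re}\,z)}$ equals the constant $\gamma>0$, then $\vp$ is a potential for $(4\pi)^n\gamma\,dx$. Now apply Theorem \ref{thm:A}.

(ii) Let $\mu=V\sum_{m\in\Z^n}\delta_m$ and $\vp(m)=-\log a_m$. Then $e^\psi=V\Theta$, and the stated condition is exactly \eqref{eq:S}. The measure $\mu$ has density $V$, and a $\Z^n$-periodic function is constant on $\Z^n$. So both implications follow from Theorem \ref{thm:B}. \qed

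\begin{thebibliography}{99}

\bibitem{AL87} M. Avellaneda, F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{Be20} R. J. Berman, \emph{The Sinkhorn algorithm, parabolic optimal transport and geometric Monge--Amp\`ere equations}, Numer. Math. 145 (2020), 771--836.

\bibitem{Be60} A. Beurling, \emph{An automorphism of product measures}, Ann. of Math. 72 (1960), 189--200.

\bibitem{BG99} S. G. Bobkov, F. G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. 163 (1999), 1--28.

\bibitem{Ca90} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

\bibitem{CL03} L. Caffarelli, Y. Y. Li, \emph{An extension to a theorem of J\"orgens, Calabi, and Pogorelov}, Comm. Pure Appl. Math. 56 (2003), 549--583.

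\bibitem{CL04} L. Caffarelli, Y. Y. Li, \emph{A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 97--120.

\bibitem{Ca58} E. Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K. J\"orgens}, Michigan Math. J. 5 (1958), 105--126.

\bibitem{CY77} S.-Y. Cheng, S.-T. Yau, \emph{On the regularity of the Monge--Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$}, Comm. Pure Appl. Math. 30 (1977), 41--68.

\bibitem{CuL07} F. Cuccu, A. Loi, \emph{Balanced metrics on $\C^n$}, J. Geom. Phys. 57 (2007), 1115--1123.

\bibitem{Do09} S. K. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q. 5 (2009), 571--618.

\bibitem{En06} M. Engli\v{s}, \emph{Weighted Bergman kernels and balanced metrics}, RIMS K\^oky\^uroku 1487 (2006), 40--54.

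\bibitem{Fi17} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.

\bibitem{Fo40} R. Fortet, \emph{R\'esolution d'un syst\`eme d'\'equations de M. Schr\"odinger}, J. Math. Pures Appl. 19 (1940), 83--105.

\bibitem{GO20} M. Goldman, F. Otto, \emph{A variational proof of partial regularity for optimal transportation maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 1209--1233.

\bibitem{Gu16} C. E. Guti\'errez, \emph{The Monge--Amp\`ere equation}, second edition, Birkh\"auser, 2016.

\bibitem{GK25} R. S. Gvalani, L. Koch, preprint on large-scale regularity for entropic optimal transport, arXiv, 2025.

\bibitem{JW07} H.-Y. Jian, X.-J. Wang, \emph{Continuity estimates for the Monge--Amp\`ere equation}, SIAM J. Math. Anal. 39 (2007), 608--626.

\bibitem{JLTT25} T. Jin, Y. Y. Li, H. V. Tran, X. Tu, \emph{A Liouville theorem for convex functions with periodic Monge--Amp\`ere measure}, preprint, 2025.

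\bibitem{Jo54} K. J\"orgens, \emph{\"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$}, Math. Ann. 127 (1954), 130--134.

\bibitem{La92} M. Laczkovich, \emph{Uniformly spread discrete sets in $\R^d$}, J. London Math. Soc. 46 (1992), 39--57.

\bibitem{Le14} C. L\'eonard, \emph{A survey of the Schr\"odinger problem and some of its connections with optimal transport}, Discrete Contin. Dyn. Syst. 34 (2014), 1533--1574.

\bibitem{LL22} Y. Y. Li, S. Lu, \emph{Monge--Amp\`ere equation with bounded periodic data}, Anal. Theory Appl. 38 (2022), 128--147.

\bibitem{MW86} J. Miles, J. Williamson, \emph{A characterization of the exponential function}, J. London Math. Soc. 33 (1986), 110--116.

\bibitem{Po72} A. V. Pogorelov, \emph{On the improper convex affine hyperspheres}, Geom. Dedicata 1 (1972), 33--46.

\end{thebibliography}
\end{document}
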